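\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Ol}[1]{\Omega^{#1}_{\log}}
\newcommand{\pf}{\noindent{\sf Proof}: }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\bf\Large Mond's conjecture in corank one\\[2mm] and in dimensions three and four}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{abstract}
Mond's conjecture predicts that the $\cA_e$-codimension of a finitely determined germ $(\C^n,S)\to(\C^{n+1},0)$ is at most its image Milnor number, with equality in the quasihomogeneous case. We first bound the projective dimension of the modules of logarithmic forms along the image of a stable map. A division theorem for these forms then proves the conjecture for germs of corank one in every dimension, and for germs of any corank when $n\le 4$.
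\end{abstract}

\section{Introduction}

The Tjurina number of an isolated hypersurface singularity never exceeds its Milnor number, and the two agree for a quasihomogeneous equation. Mond proposed in [M1] the same comparison for parametrized hypersurfaces.

Let $f\colon(\C^n,S)\to(\C^{n+1},0)$, with $S$ finite, be a germ of finite $\cA_e$-codimension $\codim(f)$. If $n<15$, or if $f$ has corank at most one, then $f$ has a stable perturbation. The image of this perturbation is homotopy equivalent to a wedge of $n$-spheres, and their number $\mu_I(f)$ is the image Milnor number. Mond's conjecture states that
$$
\codim(f)\le\mu_I(f),\qquad\mbox{with equality if $f$ is quasihomogeneous.}
$$

The case $n=2$ is proved in [JS] and [M1], and the case $n=1$ in [M2]. The analogous statement for discriminants is a theorem of Damon and Mond [DM], whose proof relies on the freeness of the discriminant. Images of stable maps are not free in general.

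For $n\ge3$, one finds results on fold maps in [H] and on corank one germs of codimension one in [CMW]. It is shown in [GN] that $\mu_I(f)=0$ implies stability. In [FNP], Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort-Sanchis reduce the conjecture to the Cohen--Macaulay property of a Jacobian module. Very recently, Rim\'anyi [R] treated germs of corank one with $n=3$. To our knowledge, the conjecture has remained open in corank one for every $n\ge4$, and in higher corank for every $n\ge3$.

We prove it {\bf in corank one for every $n$, and in every corank for $n\le4$}. More precisely, in these cases and for $n\ge2$, theorem \ref{main} gives
$$
\mu_I(f)=\codim(f)+\dim_\C\frac{J(g)+(g)}{J(g)}\,,
$$
where $g$ is a reduced equation of the image and $J(g)$ is its Jacobian ideal. Germs of corank at least two with $5\le n\le14$ are not covered.

Part of our argument has a parallel in Monnier's computation of the cohomology of a plane Poisson structure [Mo]. There, the Euler field removes from a vector field the part which rescales the equation, and de Rham's division theorem [dR] controls what is left. The deformation space can then be compared with a Milnor algebra. We use two analogous tools for logarithmic forms: Euler fields make the division trivial at stable points, and a depth estimate carries it across the unstable point.

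Section 2 contains the division theorem. In section 3 we obtain the depth estimate for stable maps, which is the main new ingredient. In section 4 we deduce the conjecture, following the scheme of [DM] and [FNP].

\section{Logarithmic forms}

Let $\cX=\{G=0\}$ be a reduced hypersurface in $(\C^m,0)$. We write $\Der$ for the module of vector fields $\delta$ such that $\delta G\in(G)$. We write $\Ol k$ for the module of meromorphic $k$-forms $\omega$ such that $G\omega$ and $G\,d\omega$ are holomorphic. By Hartogs' theorem, this condition may be tested outside an analytic subset of codimension two.

The module $\Ol\bullet$ is closed under exterior product, under $d$, and under contraction with $\Der$ (see [Sa]). The module $\Ol m$ is free on $dx_1\wedge\dots\wedge dx_m/G$, and contraction with this form identifies $\Der$ with $\Ol{m-1}$. Projective dimension over the ambient ring $\cO$ is denoted by $\pd$.

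The next statement is a logarithmic form of the Buchsbaum--Rim complex [BR]. The condition $\pd\Ol k\le k$ is known as tameness. It is used in a similar way to obtain Cohen--Macaulay critical loci in [CDFV] and [W].

\begin{theo}\label{division}
Let $\omega_1,\dots,\omega_s\in\Ol1$, with $n=m-s\ge1$, and let $M$ be the cokernel of
$$
\Der\longrightarrow\cO^s,\qquad\delta\longmapsto\big(\omega_1(\delta),\dots,\omega_s(\delta)\big).
$$
Suppose that the support of $M$ has codimension at least $n+1$, that $\pd\Der\le n$, and that $\pd\Ol k\le k$ for $k\le n-1$. Then $M$ is zero or Cohen--Macaulay of codimension $n+1$.
\end{theo}

\pf Let $T_a$ be the space of homogeneous polynomials of degree $a$ in $\tau_1,\dots,\tau_s$. Consider the complex
$$
0\to\Ol0\otimes T_{n-1}\to\Ol1\otimes T_{n-2}\to\dots\to\Ol{n-1}\otimes T_0\to\Ol{m-1}\to(\Ol m)^s\to0.
$$
The first arrows are $\sum_i\omega_i\wedge\partial/\partial\tau_i$. The arrow into $\Ol{m-1}$ is the product with $\omega_1\wedge\dots\wedge\omega_s$, and the next one is $\alpha\mapsto(\omega_i\wedge\alpha)_i$. Put $(\Ol m)^s$ in homological degree $0$. Then $H_0=M$, and $\Ol k\otimes T_{n-1-k}$ sits in degree $n+1-k$.

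We first show that the complex is exact at a point outside the support of $M$. There we have $\delta_1,\dots,\delta_s\in\Der$ with $\omega_i(\delta_j)=1$ for $i=j$ and $0$ otherwise. Hence $\Ol\bullet=\Lambda^\bullet\otimes R^\bullet$, where $\Lambda^\bullet$ is the exterior algebra over $\C$ on the $\omega_i$, and $R^\bullet$ is the common kernel of the contractions $\iota_{\delta_i}$. Note that $R^l=0$ for $l>n$. The complex splits according to $l$.
\begin{itemize}
\item For $l\le n-2$ we get $R^l$ tensored with the Koszul complex
$$0\to\Lambda^0\otimes T_a\to\dots\to\Lambda^a\otimes T_0\to0,\qquad a=n-1-l>0.$$
It is exact, since $\frac1a\sum_i\tau_i\iota_{\delta_i}$ is a contracting homotopy.
\item For $l=n-1$ we get $R^l$ tensored with the isomorphism $\Lambda^0\to\Lambda^s$.
\item For $l=n$ we get $R^l$ tensored with the isomorphism $\Lambda^{s-1}\to(\Lambda^s)^s$.
\end{itemize}

By hypothesis, the term of degree $i$ has projective dimension at most $n+1-i$. Taking successive mapping cones, we obtain a quasi-isomorphic complex of finite free modules in degrees $0,\dots,n+1$. Its homology is supported in codimension at least $n+1$. By the acyclicity lemma [PS, Lemme 1.8], it is a resolution of $M$. Thus $\pd M\le n+1$, which gives the result.\qed

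\section{Local models of stable maps}

\noindent{\bf Notations:} Let $\varphi\colon(\C^{m-1},S)\to(\C^m,0)$ be a finite germ. We denote by $\theta_m$ the module of vector fields on the target and by $\theta(\varphi)$ the module of vector fields along $\varphi$. We put
$$
\cN_\varphi=\theta(\varphi)/d\varphi(\theta_{m-1}),\qquad T^1_\varphi=\operatorname{coker}(\theta_m\to\cN_\varphi).
$$
Then $\codim(\varphi)=\dim_\C T^1_\varphi$, and $\varphi$ is {\bf stable} if $T^1_\varphi=0$. The {\bf corank} is the largest corank of a branch. The {\bf multiplicity} is the sum of the dimensions of the local algebras of the branches.

We use the following classical facts, due to Mather and Morin (see [MN]).
\begin{itemize}
\item[(a)] Two stable germs with isomorphic local algebras become equivalent after multiplication by identity maps. Every unfolding of a stable germ is trivial.
\item[(b)] For a stable map, the points of the target over which the germ has corank at most one, $b$ branches and multiplicity $\ell$ form a set of codimension $2\ell-b$. Those over which it has corank at least two form a set of codimension at least $7$. The image has normal crossings where all branches are immersive.
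\item[(c)] A stable germ of corank at most one is quasihomogeneous in suitable coordinates.
\end{itemize}

\begin{lem}\label{lift}
If $\varphi$ is generically one-to-one and is an immersion outside a set of codimension two, then the kernel of $\theta_m\to\cN_\varphi$ is the module $\Der$ of its image. If $\varphi$ is stable, then $\cN_\varphi=\theta_m/\Der$ and $\pd\Der\le1$.
\end{lem}

\pf A vector field in the kernel lifts to the source, so it is tangent to the image. Conversely, a field tangent to the image lifts uniquely on the immersive locus, and the lift extends by Hartogs' theorem.

The modules $\theta_{m-1}$ and $\theta(\varphi)$ have projective dimension $1$ over the target, and $d\varphi$ is injective. So $\pd\cN_\varphi\le2$, and the last claim follows.\qed

For the rest of this section, $F\colon U\to V$ is a small finite representative of a stable germ, $m=\dim V$, and $\cX=F(U)$. Our aim is the following theorem.

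\begin{theo}\label{tame}
We have $\pd\Ol k\le k$ for every $k$ if $F$ has corank at most one, and for $k\le3$ whatever the corank of $F$.
\end{theo}

We will filter $\Ol k$ by the number of poles and identify the quotients with alternating forms on the multiple point spaces. Such forms were used by Goryunov and Mond [GM] to study vanishing cohomology.

\medskip
\noindent{\bf Multiple points:} For $j\ge1$, consider the $j$-tuples of distinct points of $U$ with the same image. Let $D^j$ be the {\it normalization} of the closure of this set in $U^j$. It has an action of the symmetric group $S_j$ and a finite map $\epsilon_j\colon D^j\to V$.

Let $\Omega^{[q]}_{D^j}$ be the coherent sheaf of $q$-forms which are holomorphic on the smooth locus of $D^j$. Let $\cA^q_j$ be the direct summand of $\epsilon_{j*}\Omega^{[q]}_{D^j}$ on which $S_j$ acts by the sign. We also put $\cA_0^q=\Omega^q_V$.

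\begin{lem}\label{multiple}
Suppose that $F$ has corank at most one, or that $j+q\le3$. Then $D^j$ is empty or of pure dimension $m-j$, and $\pd\cA^q_j\le j$.
\end{lem}

\pf The cases $j\le1$ are clear. Multiplying $F$ by the identity of $\C$ replaces $\cA_j^q$ by the pull-back of $\cA_j^q\oplus\cA_j^{q-1}$. By (a), we may therefore work with any stable germ having the same local algebras as $F$.

Let $r\ge1$ be at least the corank. Let $\cP$ be the space of polynomial maps $\C^r\to\C^{r+1}$ of degree at most $d$, with $d$ large, and consider the projection
$$
\{(z,p)\in\C^r\times\cP\;:\;p(z)=0\}\longrightarrow\cP.
$$
Each local algebra $Q_i$ of $F$ is a finite-dimensional quotient of $\C\{z_1,\dots,z_r\}$ by $r+1$ elements. By interpolation, there is a $p\in\cP$ having these algebras at some of its isolated zeros. The germ of the projection at these zeros is stable, because $\cP$ surjects onto $\bigoplus_iQ_i^{r+1}$. We take it for $F$.

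Then $D^j$ is an open piece of an affine variety, which we also call $D^j$. It is the normalized closure of the set of $(z_1,\dots,z_j,p)$ where the $z_i$ are distinct zeros of $p$. This set is a vector bundle over a configuration space, so it is irreducible of dimension $m-j$. It suffices to show that $\cA_j^q$ has depth at least $m-j$.

\medskip
\noindent\underline{Corank one.} Take $r=1$. The closure consists of the $(z_1,\dots,z_j,p)$ such that $\prod_i(z-z_i)$ divides both components of $p$. This is a vector bundle over $\C^j$. So $D^j$ is smooth, and $\cA_j^q$ is a summand of the direct image of a locally free sheaf under a finite map. This settles the first case. From now on $r\ge2$.

\medskip
\noindent\underline{Double points.} Write the two points as $c\pm v$, and put
$$
p_0=\tfrac12\big(p(c+v)+p(c-v)\big),\qquad\alpha=\tfrac12\int_{-1}^1dp(c+tv)\,dt .
$$
Then $p(c\pm v)=p_0\pm\alpha v$, and both $p_0$ and $\alpha$ are even in $v$. For fixed $(c,v)$, the entries of $p_0$ and $\alpha$, together with the Taylor coefficients of $p$ at $c$ of order at least two, are linear coordinates on $\cP$.

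Let $\PP=\PP^{r-1}$ be the space of lines $L\subset\C^r$, let $Q=\cO^r/\cO(-1)$ be its tautological quotient bundle, and set
$$
B=\{(L,c,v,p)\;:\;v\in L,\ p_0=0,\ \alpha L=0\}.
$$
The projection $\tau\colon B\to\PP$ makes $B$ the total space of the sum of $\cO(-1)$, $(Q^*)^{r+1}$ and a trivial bundle. The involution acts by $-1$ on the first summand only.

The induced map $B\to D^2$ is projective and birational. It is an isomorphism outside the set $\{v=0,\ \operatorname{rank}\alpha\le r-2\}$, which has codimension $4$ in $B$. Hence $\Omega^{[q]}_{D^2}$ is the direct image of $\Omega^q_B$.

We use Castelnuovo--Mumford regularity on $\PP$. The bundle $Q$ is $0$-regular, $Q^*$ is $1$-regular, and $\Omega^1_\PP$ is $2$-regular. The tensor product of an $a$-regular and a $b$-regular vector bundle is $(a+b)$-regular [L, 1.8.9]. Now $\tau_*\cO_B$ is a direct sum of summands of bundles $Q^{\otimes l}(a)$ with $a\ge0$, where $a$ is the degree in $v$. All of these are $0$-regular. Therefore, for an $a$-regular vector bundle $\mathcal G$ on $\PP$,
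\begin{equation}\label{reg}
H^i(B,\tau^*\mathcal G)=0\qquad\mbox{for }i\ge\max(a,1).
\end{equation}
In particular $\cO_B$ has no higher cohomology. So $D^2$ has rational singularities, and it is Cohen--Macaulay [KM, 5.10]. This proves the lemma for $\cA_2^0$.

We turn to $\cA^1_2$. The sheaf $\Omega^1_B$ contains $\tau^*\Omega^1_\PP$, and the quotient is a sum of pull-backs of $\cO(1)$, $Q$ and $\cO$. By (\ref{reg}), this quotient has no higher cohomology. The odd part of $\tau_*\tau^*\Omega^1_\PP$ only involves degrees $a\ge1$ in $v$, so it is a sum of $1$-regular bundles. Hence the odd part of $H^i(B,\Omega^1_B)$ vanishes for $i>0$.

The canonical bundle of $B$ is $\tau^*\cO(-r+1+(r+1))=\tau^*\cO(2)$. So $\Omega_B^{m-3}\simeq T_B\otimes\tau^*\cO(2)$ is an iterated extension of pull-backs of $Q(3)$, $\cO(1)$, $Q^*(2)$ and $\cO(2)$. By (\ref{reg}), it has no higher cohomology.

Let $\pi\colon B\to D^2/S_2$ be the natural projective map. We have shown that the odd summand of $R\pi_*\Omega^1_B$ is a single sheaf. Its Grothendieck dual is a summand of $R\pi_*\Omega_B^{m-3}[m-2]$, which is concentrated in one degree. So this sheaf is Cohen--Macaulay of dimension $m-2$. This proves the lemma for $\cA^1_2$.

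\medskip
\noindent\underline{Triple points.} We add the third point by a residual construction, as in Kleiman's iteration [K]. Let $B'=\{(L,c,v):v\in L\}$, and define
$$
\Xi'=\{(L,c,v,z)\in B'\times\C^r\;:\;z-c\in L,\ (z-c)^{\otimes2}=v^{\otimes2}\mbox{ in }L^{\otimes2}\}.
$$
This is a flat family of subschemes of $\C^r$ of length two. The space $B$ is the vector bundle over $B'$ formed by the $p$ which vanish on the corresponding subscheme.

In suitable local coordinates, the ideal of $\Xi'$ is $(w_1^2-\lambda^2,w_2,\dots,w_r)$. The blow-up $Y'$ of $B'\times\C^r$ along $\Xi'$ is thus locally either smooth or the product of a manifold with the quadric cone $w_1^2-\lambda^2=\mu w_2$. So $Y'$ has rational singularities.

Let $\Xi\subset B\times\C^r$ be the pull-back of $\Xi'$. Let $Y=Y'\times_{B'}B$ be the blow-up along $\Xi$, with exceptional divisor $E$. Since $p(z)$ vanishes on $\Xi$, it defines a section of $\cO_Y(-E)^{r+1}$. This section is linear on the fibres of $Y\to Y'$. It is surjective on each fibre, because the ideal of $\Xi'$ is locally generated by polynomials of degree at most two in $z$.

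Its zero scheme $K$ is therefore a vector bundle over $Y'$. In particular $K$ is irreducible, has rational singularities, and maps projectively and birationally onto $D^3$. If $\cO_K$ has no higher cohomology, then $D^3$ has rational singularities, and the lemma follows for $\cA^0_3$.

The Koszul complex resolves $\cO_K$ by sums of copies of $\cO_Y(aE)$, placed in homological degree $a$. So it is enough to prove that
\begin{equation}\label{koszul}
H^i(Y,\cO_Y(aE))=0\qquad\mbox{for }0\le a\le r+1\mbox{ and }i>a.
\end{equation}
For $a=0$, this follows from (\ref{reg}), since $\Xi$ is regularly embedded. For $a\ge1$ we argue by induction, with the exact sequences
$$
0\to\cO_Y((a-1)E)\to\cO_Y(aE)\to\cO_E(-a)\to0 .
$$
Here $E$ is the bundle of lines in the normal bundle $\nu$ of $\Xi$, which has rank $r$. So $\cO_E(-a)$ has no cohomology for $1\le a\le r-1$, and
$$
H^i(E,\cO_E(-r))=H^{i-r+1}(\Xi,\det\nu),
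$$
$$
H^i(E,\cO_E(-r-1))=H^{i-r+1}(\Xi,\nu\otimes\det\nu).
$$
The equations of $\Xi$ show that $\nu$ is an extension of the pull-backs of $Q$ and $\cO(-2)$. Hence $\det\nu$ is the pull-back of $\cO(-1)$, and $\nu\otimes\det\nu$ is an extension of the pull-backs of $Q(-1)$ and $\cO(-3)$.

The direct image of $\cO_\Xi$ on $B$ is $\tau^*(\cO\oplus\cO(1))$. By (\ref{reg}), we get $H^i(\Xi,\det\nu)=0$ for $i\ge1$ and $H^i(\Xi,\nu\otimes\det\nu)=0$ for $i\ge3$. This proves (\ref{koszul}).\qed

\noindent{\bf Residues:} Let $V_0\subset V$ be the open set over which $F$ is an immersion. Its complement has codimension at least three, and $\cX$ has normal crossings in $V_0$.

Fix $k$. On $V_0$, let $W_j\subset\Ol k$ be the subsheaf generated by the products of $j$ logarithmic $1$-forms with holomorphic $(k-j)$-forms. The iterated Poincar\'e residue gives exact sequences on $V_0$ [De, 3.1.5]:
\begin{equation}\label{res}
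0\longrightarrow W_{j-1}\longrightarrow W_j\stackrel{\rm Res}{\longrightarrow}\cA_j^{k-j}\longrightarrow0\qquad(1\le j\le k).
\end{equation}
We extend $W_j$ to $V$ by direct image. By Hartogs' theorem, $W_0=\Omega^k_V$ and $W_k=\Ol k$.

For $j\ge2$, we say that a point of $V$ is {\bf of type $C_j$} if the germ of $F$ over it has corank one, multiplicity $j$ and $j-1$ branches. It then consists of one cross-cap and $j-2$ immersive sheets.

\begin{lem}\label{crosscap}
Near a point of type $C_j$, the residue extends to $V$ and the sequence (\ref{res}) is exact.
\end{lem}

\pf There are coordinates $(w_1,w_2,w_3,x_3,\dots,x_j,t)$, where $t$ stands for several variables, in which
$$
G=h\,x_3\cdots x_j,\qquad h=w_3^2-w_1^2w_2 .
$$
No point has more than $j$ sheets, so $W_j=\Ol k$. Put $w_2=z^2$. The space $D^j$ is a disjoint union of copies of the manifold with coordinates $(z,t)$, and $\cA_j^q$ is identified with the $q$-forms which are odd under $z\mapsto-z$.

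Consider the forms
$$
\eta=d\log(w_3-w_1z)\wedge d\log(w_3+w_1z),\qquad\xi=\frac{dx_3}{x_3}\wedge\dots\wedge\frac{dx_j}{x_j}.
$$
A direct computation gives
$$
z\eta=\frac{2w_2\,dw_3\wedge dw_1+w_1\,dw_3\wedge dw_2}{h},\qquad dz\wedge\eta=\frac{dw_2\wedge dw_3\wedge dw_1}{h}.
$$
So $z\eta\wedge\xi$ and $dz\wedge\eta\wedge\xi$ are logarithmic forms on $V$. Up to sign, their residues are $z$ and $dz$. These generate all odd forms over the holomorphic forms in $(w_2,t)$. Hence every section of $\cA_j^{k-j}$ is a residue.

It remains to see that the residue of any $\omega\in\Ol k$ is holomorphic along $z=0$. This holds in top degree, because $\Ol m$ is generated by $dz\wedge\eta\wedge\xi\wedge dt$, where $dt$ is the volume form in the variables $t$.

In general, write $\operatorname{Res}\omega=\beta+dz\wedge\gamma$ on $z\ne0$, where $\beta$ and $\gamma$ do not contain $dz$. Multiply $\omega$ by the products of the $dt_i$ which bring it to top degree. This shows that all coefficients of $\gamma$ are holomorphic. The same argument applied to $d\omega$ shows that $\partial\beta/\partial z-d_t\gamma$ is holomorphic. So $\partial\beta/\partial z$ is holomorphic, and hence so is $\beta$.

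Finally, the kernel of the residue is $W_{j-1}$ by definition.\qed

\noindent{\sf Proof of theorem \ref{tame}}: We show by induction on $j\le k$ that $W_j$ is coherent with $\pd W_j\le j$. This is clear for $j=0$. Let $j\ge1$.

Consider a point of $\epsilon_j(D^j)\setminus V_0$ over which $F$ has corank one, multiplicity $\ell$ and $b$ branches. Then $\ell\ge j$ and $\ell>b\ge1$. Therefore $2\ell-b\ge j+2$, unless the point is of type $C_j$. Points of higher corank have codimension at least $7$, and when they are present we have $j\le3$.

By (b), there is thus a closed analytic set $Z\subset V\setminus V_0$ of codimension at least $j+2$ with the following property: every point outside $Z$ lies in $V_0$, or lies outside $\epsilon_j(D^j)$, or is of type $C_j$. Outside $\epsilon_j(D^j)$ we have $W_j=W_{j-1}$ and $\cA_j^{k-j}=0$. With lemma \ref{crosscap}, it follows that (\ref{res}) is exact on $V\setminus Z$.

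Let $\iota\colon V\setminus Z\to V$ be the inclusion. The sheaves $W_{j-1}$ and $W_j$ are unchanged by $\iota_*\iota^*$, by their definition. So is $\cA_j^{k-j}$, since $\epsilon_j^{-1}(Z)$ has codimension at least two in the normal space $D^j$.

By induction, $W_{j-1}$ has depth at least $m-j+1\ge\dim Z+3$. Scheja's theorem [Sc] says that the local cohomology sheaves $\mathcal H^i_Z$ of a coherent sheaf of depth at least $\dim Z+3$ vanish for $i\le2$. Hence
$$
R^1\iota_*\iota^*W_{j-1}=\mathcal H^2_Z(W_{j-1})=0 .
$$
So (\ref{res}) is exact on the whole of $V$. Lemma \ref{multiple} now gives $\pd W_j\le j$. The case $j=k$ is the theorem.\qed

\section{The image Milnor number}

In this section, $f\colon(\C^n,S)\to(\C^{n+1},0)$ is a germ of finite codimension with $n\ge2$. {\bf We suppose that $f$ has corank at most one or that $n\le4$.} Let $X=\{g=0\}$ be its reduced image. By the Mather--Gaffney criterion (see [MN]), $f$ is stable over every point of $X\setminus\{0\}$ near the origin. In particular, lemma \ref{lift} applies to $f$.

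Adding parameters to a stabilisation of $f$, we obtain a stable unfolding
$$
F(x,u)=(f_u(x),u),\qquad u\in\C^e,
$$
such that $f_u$ is stable for some arbitrarily small values of $u$. It has the same corank as $f$. Let $G(y,u)$ be a reduced equation of its image $\cX$, chosen so that $G(y,0)=g(y)$. We put $g_u=G(\cdot,u)$ and $X_u=\{g_u=0\}$, and we write $\m_u$ for the ideal $(u_1,\dots,u_e)$.

We consider the logarithmic forms $dG/G,du_1,\dots,du_e$ and the module
$$
M=\operatorname{coker}\Big(\Der\to\cO\oplus\cO^e,\quad\delta\mapsto\big(\delta G/G,\ \delta u_1,\dots,\delta u_e\big)\Big).
$$
It is a variant of the modules of [DM] and [FNP]. We will compute its fibre $M_0=M/\m_uM$ in two ways.

\subsection{Computation of $M_0$}

The following lemma is essentially contained in [Da] and [FNP]. We include its short proof.

\begin{lem}\label{fibre}
There is an exact sequence
$$
0\longrightarrow\frac{J(g)+(g)}{J(g)}\longrightarrow M_0\longrightarrow T^1_f\longrightarrow0 .
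$$
\end{lem}

\pf Let $\theta$ be the module of vector fields on $\C^{n+1}\times\C^e$. By lemma \ref{lift}, $\cN_F=\theta/\Der$. Since $F$ is an unfolding of $f$, we have $\cN_F/\m_u\cN_F=\cN_f$. Thus
\begin{equation}\label{normal}
\cN_f=\theta/(\Der+\m_u\theta).
\end{equation}
Dividing further by the fields $\partial/\partial y_i$ gives $T^1_f$. So $T^1_f$ is the quotient of $M_0$ by the image of the first summand $\cO$.

This image is $\cO_{\C^{n+1},0}/\mathfrak a$, where $\mathfrak a$ consists of the functions $(\delta G/G)|_{u=0}$ for those $\delta\in\Der$ which are tangent to $\{u=0\}$. It remains to prove that $\mathfrak a=(J(g):g)$.

Restricting $\delta$ to $u=0$ gives $\mathfrak a\subset(J(g):g)$. Conversely, suppose that $ag=\eta g$ for a vector field $\eta$ on $\C^{n+1}$. By lemma \ref{lift}, the class of $\eta$ in $\cN_f$ is zero. By (\ref{normal}), $\eta$ is then the restriction to $u=0$ of some $\delta\in\Der$. Hence $a\in\mathfrak a$.\qed

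\subsection{Computation of $\mu_I$}

\begin{lem}\label{support}
1- Outside $\cX$, we have $M\simeq\cO/(\partial G/\partial y_1,\dots,\partial G/\partial y_{n+1})$.\\
2- If $f_u$ is stable over $y\in X_u$, then $M$ vanishes at $(y,u)$.
\end{lem}

\pf Outside $\cX$ every vector field is logarithmic. The fields $\partial/\partial u_i$ eliminate the summand $\cO^e$, and the first claim follows.

For the second claim, note that the germ of $f_u$ over $y$ has corank at most one. When $n\le4$, this follows from (b). By (a) and (c), there are local coordinates $(y',u)$ in which $G$ is the product of a unit with a quasihomogeneous polynomial in $y'$, of degree $d>0$.

Let $W$ be the corresponding Euler field. It is logarithmic, and it vanishes at $(y,u)$. The value of its image in $\cO\oplus\cO^e$ at this point is therefore $(d,0,\dots,0)$. The fields $\partial/\partial u_i$ of the new coordinate system are also logarithmic, and their images project to a basis of $\cO^e$. We conclude by Nakayama's lemma.\qed

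We also need the following consequence of a theorem of Siersma (see [Si], [M1] or [MN, chapter 8]). If $u$ is small and $f_u$ is stable, then
\begin{equation}\label{siersma}
\mu_I(f)=\sum_{y\notin X_u}\mu(g_u,y),
\end{equation}
where the sum runs over the critical points of $g_u$ in a Milnor ball for $X$.

\begin{theo}\label{main}
Let $f\colon(\C^n,S)\to(\C^{n+1},0)$, with $n\ge2$, have finite $\cA_e$-codimension, and let $g$ be a reduced equation of its image. If $f$ has corank at most one, or if $n\le4$, then
$$
\mu_I(f)=\codim(f)+\dim_\C\frac{J(g)+(g)}{J(g)}\,.
$$
In particular $\codim(f)\le\mu_I(f)$. Equality holds if and only if $g\in J(g)$, and it holds whenever $f$ is quasihomogeneous.
\end{theo}

\pf Near the origin, $g$ has no critical point outside $X$, and $f$ is stable over $X\setminus\{0\}$. By lemma \ref{support}, the support of $M$ meets $\{u=0\}$ at most at the origin. So $M$ is a finite module over $\C\{u\}$, and its support has codimension at least $n+1$.

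We apply theorem \ref{division} with $m=n+1+e$ and $s=e+1$. We have $\pd\Der\le1$ by lemma \ref{lift}. We have $\pd\Ol k\le k$ for $k\le n-1$ by theorem \ref{tame}, since either $F$ has corank at most one or $n-1\le3$. Hence $M$ is zero or Cohen--Macaulay of dimension $e$. In both cases it is free over $\C\{u\}$.

For a small representative, the direct image of $M$ on $\C^e$ is thus locally free of rank $\dim_\C M_0$. Choose a small $u$ for which $f_u$ is stable. By lemma \ref{support}, the fibre of this direct image at $u$ is the sum of the Milnor algebras of $g_u$ at its critical points outside $X_u$. Now (\ref{siersma}) gives
$$
\dim_\C M_0=\mu_I(f),
$$
and the formula follows from lemma \ref{fibre}.

If $f$ is quasihomogeneous, we may take $g$ quasihomogeneous. The Euler relation then gives $g\in J(g)$.\qed

\subsection{Examples}

\noindent{\it A family of fold maps}: We check the formula on a known case. Let $h$ have an isolated singularity at $0\in\C^{n-1}$, and take
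$$
f(x,z)=(x,\ z^2,\ z^3+h(x)z),\qquad g=y_2^2-y_1(y_1+h)^2 .
$$
The ideal $J(g)$ is generated by $y_2$, $(y_1+h)(3y_1+h)$ and the products $y_1(y_1+h)\,\partial h/\partial x_i$. Set $y_2=0$, cancel the factor $y_1+h$, and then put $y_1=-h/3$. We find
$$
\frac{J(g)+(g)}{J(g)}\simeq\frac{J(h)+(h)}{J(h)},
$$
which has dimension $\mu(h)-\tau(h)$. This agrees with the classical values $\mu_I(f)=\mu(h)$ and $\codim(f)=\tau(h)$.

\medskip
\noindent{\it Quasihomogeneous germs of corank one}: For these germs, $\mu_I(f)$ can be computed from the weights and degrees by means of the multiple point spaces [GM]. By theorem \ref{main}, the same computation gives the number of parameters of a miniversal unfolding, in every dimension.

\begin{rem}
{\rm For $5\le n\le14$, stable germs are still quasihomogeneous, so lemmas \ref{fibre} and \ref{support} remain valid in any corank. The conjecture would follow in these dimensions from the inequalities $\pd\Ol k\le k$ for $4\le k\le n-1$. We have not proved them in corank at least two. Our argument would require control of forms of higher degree on $D^2$ and $D^3$, and of the spaces $D^j$ with $j\ge4$.}
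\end{rem}

\begin{thebibliography}{CDFV}
\small
\bibitem[BR]{BR} D. Buchsbaum, D. S. Rim, {\it A generalized Koszul complex II}, Trans. Amer. Math. Soc. 111 (1964).
\bibitem[CDFV]{CDFV} D. Cohen, G. Denham, M. Falk, A. Varchenko, {\it Critical points and resonance of hyperplane arrangements}, Canad. J. Math. 63 (2011).
\bibitem[CMW]{CMW} T. Cooper, D. Mond, R. Wik Atique, {\it Vanishing topology of codimension 1 multi-germs over $\mathbb R$ and $\C$}, Compositio Math. 131 (2002).
\bibitem[Da]{Da} J. Damon, {\it $\cA$-equivalence and the equivalence of sections of images and discriminants}, Lecture Notes in Math. 1462, Springer (1991).
\bibitem[De]{De} P. Deligne, {\it Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[DM]{DM} J. Damon, D. Mond, {\it $\cA$-codimension and the vanishing topology of discriminants}, Invent. Math. 106 (1991).
\bibitem[dR]{dR} G. de Rham, {\it Sur la division de formes et de courants par une forme lin\'eaire}, Comment. Math. Helv. 28 (1954).
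\bibitem[FNP]{FNP} J. Fern\'andez de Bobadilla, J. J. Nu\~no-Ballesteros, G. Pe\~nafort-Sanchis, {\it A Jacobian module for disentanglements and applications to Mond's conjecture}, Rev. Mat. Complut. 32 (2019).
\bibitem[GM]{GM} V. Goryunov, D. Mond, {\it Vanishing cohomology of singularities of mappings}, Compositio Math. 89 (1993).
\bibitem[GN]{GN} R. Gim\'enez Conejero, J. J. Nu\~no-Ballesteros, {\it A weak version of Mond's conjecture}, Collect. Math. 75 (2024).
\bibitem[H]{H} K. Houston, {\it On singularities of folding maps and augmentations}, Math. Scand. 82 (1998).
\bibitem[JS]{JS} T. de Jong, D. van Straten, {\it Disentanglements}, Lecture Notes in Math. 1462, Springer (1991).
\bibitem[K]{K} S. Kleiman, {\it Multiple-point formulas I: Iteration}, Acta Math. 147 (1981).
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, {\it Birational geometry of algebraic varieties}, Cambridge University Press (1998).
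\bibitem[L]{L} R. Lazarsfeld, {\it Positivity in algebraic geometry I}, Springer (2004).
\bibitem[M1]{M1} D. Mond, {\it Vanishing cycles for analytic maps}, Lecture Notes in Math. 1462, Springer (1991).
\bibitem[M2]{M2} D. Mond, {\it Looking at bent wires: $\cA_e$-codimension and the vanishing topology of parametrized curve singularities}, Math. Proc. Cambridge Philos. Soc. 117 (1995).
\bibitem[MN]{MN} D. Mond, J. J. Nu\~no-Ballesteros, {\it Singularities of mappings}, Grundlehren Math. Wiss. 357, Springer (2020).
\bibitem[Mo]{Mo} Ph. Monnier, {\it Poisson cohomology in dimension two}, Israel J. Math. 129 (2002).
\bibitem[PS]{PS} C. Peskine, L. Szpiro, {\it Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).
\bibitem[R]{R} R. Rim\'anyi, {\it Mond's conjecture for corank-one maps from $\C^3$ to $\C^4$}, arXiv:2610.03331 (2026).
\bibitem[Sa]{Sa} K. Saito, {\it Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo 27 (1980).
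\bibitem[Sc]{Sc} G. Scheja, {\it Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. 144 (1961).
\bibitem[Si]{Si} D. Siersma, {\it Vanishing cycles and special fibres}, Lecture Notes in Math. 1462, Springer (1991).
\bibitem[W]{W} U. Walther, {\it The Jacobian module, the Milnor fiber, and the $D$-module generated by $f^s$}, Invent. Math. 207 (2017).
\end{thebibliography}

\end{document}
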